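\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prb}[thm]{Problem}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{ntn}{Notation}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\arabic*)},leftmargin=*}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title{\bfseries On the Imry--Ma phenomenon for arbitrary graphs\\ of quadratic volume growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Ising model in an arbitrarily weak Gaussian random field has exponentially decaying boundary influence, and hence a unique Gibbs measure, at all temperatures on every graph whose balls of radius $r$ have $O(r^{2})$ vertices. No symmetry, planarity, doubling property or embedding into a lattice is assumed. The conclusion persists beyond this critical order, for volume growth $o(r^{2}(\log r)^{2/5})$. We also construct, for each $\gamma>2$, a graph of volume growth $r^{2}(\log r)^{\gamma}$ on which the model has long-range order. The critical volume growth for the Imry--Ma phenomenon is thereby determined up to a power of the logarithm.
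\end{abstract}

\section{Introduction}\label{sec:intro}

This paper concerns the effect of a random magnetic field on the ferromagnetic Ising model on a general graph. Let $G=(\mathcal V,\mathcal E)$ be an infinite, connected, locally finite graph, with graph distance $d$ and closed balls $B(x,r)$. Its \emph{volume growth function} is
\[
V(r):=\sup_{x\in\mathcal V}\#B(x,r).
\]
Let $J\in(0,\infty)$ and let $(J_{xy})_{xy\in\mathcal E}$ be non-negative couplings with $\sum_{y}J_{xy}\le J$ for any $x\in\mathcal V$. For a finite set $\Lambda\subset\mathcal V$ with outer vertex boundary $\partial\Lambda$ and a field $\eta\in\mathbb R^{\mathcal V}$, set
\[
H_{\eta}(\sigma):=-\sum_{xy\in\mathcal E_{\Lambda}}J_{xy}\sigma_{x}\sigma_{y}-\sum_{x\in\Lambda}\eta_{x}\sigma_{x},
\qquad\sigma\in\{-1,1\}^{\Lambda\cup\partial\Lambda},
\]
where $\mathcal E_{\Lambda}$ is the set of edges meeting $\Lambda$. For $\beta\in(0,\infty)$ and $\tau\in\{-1,1\}^{\partial\Lambda}$, let $\mu^{\tau}_{\Lambda,\eta}$ be the probability measure proportional to $e^{-\beta H_{\eta}}$ on $\{\sigma\mid\sigma|_{\partial\Lambda}=\tau\}$. In the \emph{random field Ising model} one takes
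\begin{equation}\label{eq:field}
\eta=b+\eps h,
\end{equation}
where $b\in\mathbb R^{\mathcal V}$ is deterministic, $\eps>0$, and $(h_{x})_{x\in\mathcal V}$ are independent standard Gaussian variables, with expectation $\E$. The \emph{boundary influence} is
\[
\delta^{\Lambda}_{x}(\eta):=\mu^{+}_{\Lambda,\eta}(\sigma_{x}=1)-\mu^{-}_{\Lambda,\eta}(\sigma_{x}=1),
\qquad m_{L}(x):=\E\,\delta^{B(x,L)}_{x}(\eta).
\]
By the FKG inequality, $\delta^{\Lambda}_{x}$ is non-negative and non-increasing in $\Lambda$, and the Gibbs measure is almost surely unique if and only if $\lim_{L\to\infty}m_{L}(x)=0$ for any $x\in\mathcal V$.

Imry and Ma \cite{IM} predicted that any $\eps>0$ destroys long-range order on $\Z^{2}$, whereas order survives weak disorder on $\Z^{3}$. The first statement was proved by Aizenman and Wehr \cite{AW} and the second in \cite{Imb,BK}; see \cite{DZ} for a short proof of the latter. The two-dimensional result was later sharpened as follows.

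\begin{thm}[\cite{DX,AHP}]\label{thm:known}
For the nearest-neighbor model on $\Z^{2}$ with constant couplings and constant $b$, the influence $m_{L}(0)$ decays exponentially in $L$ for any $\eps>0$ and any $\beta$.
\end{thm}

These results depend on the structure of the lattice. The proofs of uniqueness in \cite{AW} and of power-law decay for finite-range interactions in \cite{AP} use translation invariance. Dario, Harel and Peled \cite{DHP} dispense with it on $\Z^{2}$, but then control only spatial averages. The proofs of Theorem \ref{thm:known} use in addition the tortuosity criterion of \cite{AB}, whose verification requires planarity, as pointed out in \cite[Section 1.2]{AHP}. The Imry--Ma heuristic, on the other hand, refers only to volume. It compares the cost $V(r)/r$ of a domain wall at scale $r$ with the fluctuation $\sqrt{V(r)}$ of the field, and is inconclusive exactly when $V(r)$ has order $r^{2}$. The works above thus leave the following problem open.

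\begin{prb}\label{prb:main}
Does the Imry--Ma phenomenon occur on every graph with $V(r)=O(r^{2})$?
\end{prb}

Our main result answers it affirmatively, with exponential decay and with some room in the hypothesis.

\begin{thm}\label{thm:main}
Assume that $V(r)=o(r^{2}(\log r)^{2/5})$ as $r\to\infty$. Then for any $\eps>0$ there exists $\xi\in(0,\infty)$, depending only on $G$ and $J/\eps$, such that for any $\beta$, $b$ and $(J_{xy})$ as above,
\begin{equation}\label{eq:decay}
m_{L}(x)\le e^{1-L/\xi}\qquad\textrm{for any $x\in\mathcal V$ and any $L\in\mathbb N$.}
\end{equation}
In particular, the Gibbs measure is almost surely unique.
\end{thm}

We deduce it from the following criterion, which involves only finitely many radii.

\begin{thm}\label{thm:finite}
There exists a universal constant $c_{0}$ with the following property. Let $N\in[1,\infty)$ and set
\begin{equation}\label{eq:Omega}
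\Omega:=N(1+J/\eps)^{2},\qquad\xi:=\exp(c_{0}\Omega^{5/2}).
\end{equation}
If $V(r)\le Nr^{2}$ for any $r\in[1,\xi]$, then \eqref{eq:decay} holds.
\end{thm}

Only the exponent of the logarithm in Theorem \ref{thm:main} can be improved.

\begin{thm}\label{thm:example}
Let $\gamma>2$. There exist a graph of degree at most $6$ with $V(r)=O(r^{2}(\log r)^{\gamma})$ and a vertex $o$ such that, for $J_{xy}=1$, $b=0$, all sufficiently small $\eps$ and all sufficiently large $\beta$, we have $m_{L}(o)\ge\frac12$ for any $L\in\mathbb N$.
\end{thm}

\begin{rmk}
\begin{enumerate}
\item Since $\xi$ does not depend on $\beta$, \eqref{eq:decay} passes to the limit $\beta\to\infty$. It then bounds the probability that the plus and minus ground states in $B(x,L)$ differ at $x$.
\item Theorem \ref{thm:main} contains Theorem \ref{thm:known} and its finite-range versions. It applies equally to graphs with no lattice structure, such as products of two trees of linear growth, Laakso graphs of dimension two, and the graphs of superquadratic growth obtained in Section \ref{sec:example} for $\gamma\in(0,\frac25)$.
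\item On a graph of quadratic growth, Theorem \ref{thm:finite} bounds the decay length by $\exp(O(\eps^{-5}))$ as $\eps\downarrow0$. For $\Z^{2}$, compare the bound $\exp(\exp(O(\eps^{-2})))$ of \cite{Bar} and the exponent $4/3$ found in \cite{DW} for a weaker notion of correlation length.
\item We do not determine the optimal exponent of the logarithm, which lies in $[\frac25,2]$, and we treat only Gaussian fields.
\end{enumerate}
\end{rmk}

The starting point of the proof is the argument of Aizenman and Peled \cite{AP}. It bounds the total influence in a ball of radius $r$ by $\sqrt{V(r)}/\eps$ times the surface tension of a surrounding annulus, and bounds this tension by $J/r$ times the total influence in the annulus. For quadratic growth the powers of $r$ cancel and a large constant remains. We improve the second bound by a factor of order $(\log r)^{-1/3}$. To do so, we confine a domain wall to slabs of increasing width, and show that each tripling of the width lowers its cost by a definite multiple of the surface tension. That walls gain energy at every scale is a classical heuristic \cite{Bin}. The important point here is that all gains and errors are measured \emph{relative to the influence itself}, however small and unevenly distributed it is. This is what allows the estimate to be iterated.

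The paper proceeds as follows. Section \ref{sec:samplers} writes the free energy as the minimum of a submodular functional, which lets us cut and paste at positive temperature as one does with ground states. Section \ref{sec:tension} proves the bound on the surface tension (Theorem \ref{thm:tension}), and Section \ref{sec:decay} derives Theorems \ref{thm:main} and \ref{thm:finite} from it. Section \ref{sec:example}, which is independent of Sections \ref{sec:samplers}--\ref{sec:decay}, proves Theorem \ref{thm:example}.

\begin{ntn}
\begin{enumerate}
\item $\#A$ is the cardinality of a set $A$, $\one_{A}$ is its indicator function, and $A\triangle A'$ is the symmetric difference.
\item The symbols $\vee$, $\wedge$ and $a^{+}=a\vee0$, as well as inequalities between families indexed by vertices, are understood coordinatewise.
\item $\overline\Lambda:=\Lambda\cup\partial\Lambda$, and $\pm$ stands for a constant boundary condition. The \emph{free energy} is $F^{\tau}(\eta):=-\beta^{-1}\log\sum_{\sigma|_{\partial\Lambda}=\tau}e^{-\beta H_{\eta}(\sigma)}$.
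\item Inside an expectation $\E$, the letter $\eta$ denotes the random field \eqref{eq:field}.
\end{enumerate}
\end{ntn}

\section{The free energy as a submodular minimization problem}\label{sec:samplers}

In this section we fix a finite set $\Lambda=\{x_{1},\ldots,x_{k}\}\subset\mathcal V$, write $\delta_{x}:=\delta^{\Lambda}_{x}$, and regard the field as deterministic. The representation below is a form of the Gibbs variational principle. Closely related devices are used to prove inequalities of four functions type in \cite{KL,GRST}.

Let $(U_{x})_{x\in\overline\Lambda}$ be independent uniform variables in $(0,1)$ on an auxiliary probability space, with expectation $\bE$.

\begin{dfn}[Sampler]
A \emph{sampler} is a family $p=(p_{x})_{x\in\overline\Lambda}$ of $[0,1]$-valued random variables, considered up to null sets, such that $p_{x_{i}}$ is a Borel function of $U_{x_{1}},\ldots,U_{x_{i-1}}$ for each $i$, and $p_{x}$ is the constant $0$ or $1$ for each $x\in\partial\Lambda$. Its \emph{spins} are $\sigma_{x}(p):=2\cdot\one_{\{U_{x}<p_{x}\}}-1$, its \emph{boundary condition} is $\sigma(p)|_{\partial\Lambda}$, and its \emph{cost} is
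\[
\cH_{\eta}(p):=\bE H_{\eta}(\sigma(p))+\frac1\beta\sum_{x\in\Lambda}\bE\bigl[p_{x}\log p_{x}+(1-p_{x})\log(1-p_{x})\bigr].
\]
For samplers $p,q$ we set $z_{x}(p,q):=\bE(p_{x}-q_{x})^{+}$, which is the probability that $\sigma_{x}(p)>\sigma_{x}(q)$.
\end{dfn}

The class of samplers is closed under $\vee$ and $\wedge$, and under using one sampler on a deterministic set of vertices and another on its complement.

\begin{lem}\label{lem:variational}
Among the samplers with boundary condition $\tau$, the cost $\cH_{\eta}$ has a unique minimizer $p^{\tau}(\eta)$. The minimum is $F^{\tau}(\eta)$, and the spins of $p^{\tau}(\eta)$ have law $\mu^{\tau}_{\Lambda,\eta}$.
\end{lem}

\begin{proof}
Let $p$ have boundary condition $\tau$. Let $q_{i}\in(0,1)$ be the conditional probability under $\mu^{\tau}_{\Lambda,\eta}$ that the spin at $x_{i}$ is $1$, given that the spins at $x_{1},\ldots,x_{i-1}$ are those of $p$. We have $\beta(H_{\eta}(\sigma)-F^{\tau}(\eta))=-\log\mu^{\tau}_{\Lambda,\eta}(\sigma)$. Factorizing the right-hand side into conditional probabilities gives
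\[
\beta\bigl(\cH_{\eta}(p)-F^{\tau}(\eta)\bigr)=\sum_{i=1}^{k}\bE\Bigl[p_{x_{i}}\log\frac{p_{x_{i}}}{q_{i}}+(1-p_{x_{i}})\log\frac{1-p_{x_{i}}}{1-q_{i}}\Bigr].
\]
Each summand is non-negative, and vanishes exactly when $p_{x_{i}}=q_{i}$ almost surely. These equations determine $p$ recursively.
\end{proof}

All our cutting and pasting is done with the next lemma.

\begin{lem}[Sorting]\label{lem:sort}
Let $\eta\le\eta'$, let $p,q$ be samplers and let $A\subset\overline\Lambda$. Define $(\tilde p,\tilde q):=(p\wedge q,p\vee q)$ on $A$ and $(\tilde p,\tilde q):=(p,q)$ off $A$. Then, with $z_{x}:=z_{x}(p,q)$,
\[
\cH_{\eta}(\tilde p)+\cH_{\eta'}(\tilde q)\le\cH_{\eta}(p)+\cH_{\eta'}(q)-2\sum_{x\in A\cap\Lambda}(\eta'_{x}-\eta_{x})z_{x}+4\sum_{\substack{xy\in\mathcal E_{\Lambda}\\x\in A,\ y\notin A}}J_{xy}(z_{x}\wedge z_{y}).
\]
\end{lem}

\begin{proof}
The unordered pair $\{p_{x},q_{x}\}$ is preserved at each vertex, so the sum of the logarithmic terms does not change. The two spins at $x\in A$ are exchanged exactly when $\sigma_{x}(p)>\sigma_{x}(q)$, and this lowers the field energy by $2(\eta'_{x}-\eta_{x})$ if $x\in\Lambda$.

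Set $\Sigma:=\sigma(p)+\sigma(q)$ and $\Delta:=\sigma(p)-\sigma(q)$. The energy of an edge $xy$ in the two configurations together is $-\frac12J_{xy}(\Sigma_{x}\Sigma_{y}+\Delta_{x}\Delta_{y})$. Sorting preserves $\Sigma$ and replaces $\Delta$ by $-|\Delta|$ on $A$. Hence this energy does not increase if $x,y\in A$. If $x\in A$ and $y\notin A$, it increases by $J_{xy}\Delta_{x}^{+}\Delta_{y}\le4J_{xy}\one_{\{\Delta_{x}=\Delta_{y}=2\}}$. Taking $\bE$ proves the lemma.
\end{proof}

We set $D(\eta):=F^{-}(\eta)-F^{+}(\eta)$. Differentiating the free energies gives
\begin{equation}\label{eq:derivative}
\partial D/\partial\eta_{x}=2\delta_{x}(\eta)\qquad\textrm{for any $x\in\Lambda$.}
\end{equation}

\begin{prop}\label{prop:basic}
Let $\eta\le\eta'$. Then the following hold:
\begin{enumerate}
\item $\cH_{\eta}(p\wedge q)+\cH_{\eta'}(p\vee q)\le\cH_{\eta}(p)+\cH_{\eta'}(q)$ for any samplers $p,q$.
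\item $p^{\tau}(\eta)\le p^{\tau'}(\eta')$ if $\tau\le\tau'$. In particular, $\delta_{x}(\eta)=z_{x}(p^{+}(\eta),p^{-}(\eta))$ and
\begin{equation}\label{eq:z-delta}
z_{x}(p^{+}(\eta),p^{-}(\eta'))\le\delta_{x}(\eta)\wedge\delta_{x}(\eta').
\end{equation}
\item Each of the two numbers
\[
\cH_{\eta}\bigl(p^{+}(\eta)\wedge p^{-}(\eta')\bigr)-F^{-}(\eta),\qquad
\cH_{\eta'}\bigl(p^{+}(\eta)\vee p^{-}(\eta')\bigr)-F^{+}(\eta')
\]
is at most $D(\eta')-D(\eta)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) follows from Lemma \ref{lem:sort} with $A=\overline\Lambda$. Applied to $p^{\tau}(\eta)$ and $p^{\tau'}(\eta')$, it shows that their minimum is again a minimizer for $(\tau,\eta)$, so (2) follows by uniqueness. The two numbers in (3) are non-negative by Lemma \ref{lem:variational}, and their sum is at most $D(\eta')-D(\eta)$ by (1).
\end{proof}

\section{A logarithmic gain in the surface tension}\label{sec:tension}

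Throughout this section we fix a non-empty finite set $I\subset\mathcal V$ and $n\in\mathbb N$, and set
\[
r:=9^{n},\qquad g(x):=d(x,I),\qquad\Lambda:=\{1\le g\le5r\},\qquad M:=\{r<g\le4r\}.
\]
The boundary $\partial\Lambda$ consists of an inner part, contained in $I$, and the outer part $\{g=5r+1\}$. We write $F^{+-}$ for the free energy with plus on the inner part and minus on the outer part, and $F^{-+}$ for the reverse. The \emph{surface tension} is
\[
T(\eta):=F^{+-}(\eta)+F^{-+}(\eta)-F^{+}(\eta)-F^{-}(\eta).
\]
The goal of this section is the following estimate.

\begin{thm}\label{thm:tension}
Let $N\in[1,r]$, assume that $V(\rho)\le N\rho^{2}$ for any $\rho\in[1,r]$, and let $\Omega$ be as in \eqref{eq:Omega}. Then
\[
\E T\le1100\Bigl(\frac{\Omega}{n}\Bigr)^{1/3}\theta,\qquad\textrm{where}\quad\theta:=\frac Jr\sum_{x\in M}\E\delta_{x}.
\]
\end{thm}

We prepare its proof in a series of lemmas. First we define the cost of a wall confined to a slab.

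\begin{dfn}[Confined walls]
Let $X,Y\subset\overline\Lambda$ be disjoint, with $\partial\Lambda\subset X\cup Y$. A sampler $v$ is \emph{admissible} for $(X,Y;\eta)$ if
\[
p^{-}(\eta)\le v\le p^{+}(\eta),\qquad v=p^{+}(\eta)\ \textrm{on $X$},\qquad v=p^{-}(\eta)\ \textrm{on $Y$}.
\]
Let $W(X,Y)=W(X,Y;\eta)$ be the infimum of $\cH_{\eta}(v)$ over such $v$. For an interval $S=[a,a']\subset[2r,3r]$ with integers $a<a'$, set $X_{S}:=\overline\Lambda\cap\{g\le a\}$, $Y_{S}:=\overline\Lambda\cap\{g\ge a'\}$ and
\[
\kappa(S):=W(X_{S},Y_{S})+W(Y_{S},X_{S})-F^{+}-F^{-}.
\]
For $j\in\{0,\ldots,n\}$, let $\mathcal S_{j}$ be the subdivision of $[2r,3r]$ into intervals of length $3^{j}$, and let $\kappa_{j}$ be the average of $\E\kappa(S)$ over $S\in\mathcal S_{j}$.
\end{dfn}

These expectations are well defined. Indeed, every admissible $v$ is obtained by truncating some sampler to $[p^{-}(\eta),p^{+}(\eta)]$ and resetting it on $X\cup Y$. For a fixed sampler the resulting cost is continuous in $\eta$, so $W$ is upper semicontinuous in $\eta$. It also grows at most linearly.

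\begin{lem}\label{lem:budget}
$\kappa_{n}\ge0$ and $\kappa_{0}\le4\theta$.
\end{lem}

\begin{proof}
If $v$ and $v'$ are admissible for $(X_{S},Y_{S};\eta)$ and $(Y_{S},X_{S};\eta)$, then $v\vee v'$ and $v\wedge v'$ have boundary conditions $+$ and $-$. Thus $\kappa(S)\ge0$ by Proposition \ref{prop:basic}-(1). For $S=[a,a+1]$, sorting $p^{+}(\eta)$ and $p^{-}(\eta)$ on $X_{S}$ produces two such samplers, and Lemma \ref{lem:sort} gives $\kappa(S)\le4J\sum_{g(x)=a}\delta_{x}$. It remains to average over $a$.
\end{proof}

In the next three lemmas we fix the following data: an index $j\in\{0,\ldots,n-1\}$, with $s:=3^{j}$; an interval $S=[a,a+3s]\in\mathcal S_{j+1}$, with consecutive thirds $S_{1},S_{2},S_{3}$; and a partition of $\mathcal V$ into sets of diameter at most $r$, called \emph{clusters}. Let $\mathcal C$ be the set of clusters that meet $\{a<g<a+3s\}$, all of which lie in $M$. For $C\in\mathcal C$, set
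\[
Q_{C}:=C\cap\{a<g<a+3s\},\qquad Q_{C}^{\circ}:=C\cap\{a+s\le g\le a+2s\},
\]
and define $\cL_{C}:=\cL'_{C}+\cL''_{C}$ by
\begin{align*}
\cL'_{C}&:=W(X_{S_{3}},Y_{S_{3}})-W(X_{S_{3}}\setminus Q_{C},Y_{S_{3}})\ge0,\\
\cL''_{C}&:=W(X_{S_{1}},Y_{S_{1}})-W(X_{S_{1}},Y_{S_{1}}\setminus Q_{C})\ge0.
\end{align*}
These functions of $\eta$ are the gains obtained when a wall in $S_{3}$, or in $S_{1}$, may move freely within $Q_{C}$. The first lemma says that such gains add up.

\begin{lem}\label{lem:add}
$\sum_{C\in\mathcal C}\cL_{C}\le\kappa(S_{1})+\kappa(S_{2})+\kappa(S_{3})-3\kappa(S)$.
\end{lem}

\begin{proof}
Let $Q,Q'\subset\Lambda$ be disjoint, and let $v$ and $v'$ be admissible for $(X\setminus Q,Y;\eta)$ and $(X\setminus Q',Y;\eta)$. Then $v\wedge v'$ is admissible for $(X\setminus(Q\cup Q'),Y;\eta)$ and $v\vee v'$ is admissible for $(X,Y;\eta)$. By Proposition \ref{prop:basic}-(1), the function $Q\mapsto W(X,Y)-W(X\setminus Q,Y)$ is therefore superadditive on disjoint sets. The same holds when vertices are removed from $Y$. Since the sets $Q_{C}$ partition $\{a<g<a+3s\}$, we get
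\[
W(X_{S},Y_{S})\le W(X_{S_{3}},Y_{S_{3}})-\sum_{C}\cL'_{C},\qquad
W(X_{S},Y_{S})\le W(X_{S_{1}},Y_{S_{1}})-\sum_{C}\cL''_{C}.
\]
Now add to these the inequality $W(X_{S},Y_{S})\le W(X_{S_{2}},Y_{S_{2}})$ and the three inequalities $W(Y_{S},X_{S})\le W(Y_{S_{i}},X_{S_{i}})$, all of which follow from inclusions of the admissible classes.
\end{proof}

The second lemma shows that a wall cannot be nearly optimal in $S_{3}$ for one field and nearly optimal in $S_{1}$ for a slightly larger field, unless little influence survives the change of field.

\begin{lem}\label{lem:exchange}
Let $C\in\mathcal C$, $u>0$ and $\eta'=\eta+u\one_{Q_{C}}$, and set $z_{x}:=z_{x}(p^{+}(\eta),p^{-}(\eta'))$. Then
\[
2u\sum_{x\in Q_{C}^{\circ}}z_{x}\le\cL'_{C}(\eta)+\cL''_{C}(\eta')+4\sum_{x\in Q_{C}}\sum_{y\notin C}J_{xy}z_{x}.
\]
\end{lem}

\begin{proof}
Let $v$ be admissible for $(X_{S_{3}},Y_{S_{3}};\eta)$ and $v'$ for $(X_{S_{1}},Y_{S_{1}};\eta')$. Then $z_{x}(v,v')\le z_{x}$ everywhere, with equality on $Q_{C}^{\circ}$. Moreover $z_{x}(v,v')=0$ outside $\{a<g<a+3s\}$, because $p^{\pm}(\eta)\le p^{\pm}(\eta')$.

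Sort $v$ and $v'$ on $Q_{C}$. Since $v'\ge p^{-}(\eta)$, the sampler $\tilde v$ is admissible for $(X_{S_{3}}\setminus Q_{C},Y_{S_{3}};\eta)$. Since $v\le p^{+}(\eta')$, the sampler $\tilde v'$ is admissible for $(X_{S_{1}},Y_{S_{1}}\setminus Q_{C};\eta')$. In the last sum of Lemma \ref{lem:sort}, the edges from $Q_{C}$ to $C\setminus Q_{C}$ contribute nothing. Taking the infimum over $v$ and $v'$ yields the assertion.
\end{proof}

The third lemma goes in the opposite direction: if little influence survives, then the surface tension is small. For $A\subset M$, set
\[
e(A):=\sum_{x\in A}\ \sum_{y\textrm{ not in the cluster of }x}J_{xy}\,\delta_{x}(\eta).
\]

\begin{lem}\label{lem:cut}
Let $u>0$, and divide $\mathcal C$ arbitrarily into \emph{light} and \emph{heavy} clusters. For each light $C$, let $\eta^{C}$ be one of the two fields $\eta\pm u\one_{Q_{C}}$, and set
\[
\Delta_{C}:=|D(\eta^{C})-D(\eta)|,\qquad z^{C}_{x}:=z_{x}\bigl(p^{+}(\eta\wedge\eta^{C}),p^{-}(\eta\vee\eta^{C})\bigr).
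\]
Then
\[
T(\eta)\le\sum_{C\ \mathrm{light}}\Bigl(\Delta_{C}+\frac{4J}{s}\sum_{x\in Q_{C}^{\circ}}z^{C}_{x}\Bigr)+4\sum_{C\ \mathrm{heavy}}e(C).
\]
\end{lem}

\begin{proof}
For light $C$, set $q_{C}:=p^{+}(\eta)\wedge p^{-}(\eta^{C})$ if $\eta^{C}\ge\eta$, and $p_{C}:=p^{+}(\eta^{C})\vee p^{-}(\eta)$ otherwise. By Proposition \ref{prop:basic}-(3), $\cH_{\eta}(q_{C})-F^{-}(\eta)\le\Delta_{C}$ in the first case and $\cH_{\eta}(p_{C})-F^{+}(\eta)\le\Delta_{C}$ in the second.

Let $q$ be the maximum of $p^{-}(\eta)$ and all the $q_{C}$, and let $p$ be the minimum of $p^{+}(\eta)$ and all the $p_{C}$. By Proposition \ref{prop:basic}-(1) and Lemma \ref{lem:variational}, the excess cost $\cH_{\eta}-F^{\tau}(\eta)$ is subadditive under both $\vee$ and $\wedge$ on the samplers with boundary condition $\tau$. Therefore
\[
\cH_{\eta}(p)+\cH_{\eta}(q)\le F^{+}(\eta)+F^{-}(\eta)+\sum_{C\ \mathrm{light}}\Delta_{C}.
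\]
By construction, $z_{x}(p,q)\le\delta_{x}(\eta)$ and $z_{x}(p,q)\le z^{C}_{x}$ for any $x$ and any light $C$.

For $\ell\in\{a+s,\ldots,a+2s-1\}$, let $A_{\ell}$ be the union of $\overline\Lambda\cap\{g\le\ell\}$ and the heavy clusters. This set contains the inner part of $\partial\Lambda$ and avoids the outer part. Sorting $p$ and $q$ on $A_{\ell}$ thus produces samplers with boundary conditions $-+$ and $+-$. Consider an edge $xy$ with $x\in A_{\ell}$ and $y\notin A_{\ell}$. Either $x$ lies in a heavy cluster, which does not contain $y$, or else $g(y)=\ell+1$ and $y\in Q_{C}^{\circ}$ for a light $C$. Hence Lemmas \ref{lem:variational} and \ref{lem:sort} give
\[
T(\eta)\le\sum_{C\ \mathrm{light}}\Bigl(\Delta_{C}+4J\sum_{y\in Q_{C}^{\circ},\ g(y)=\ell+1}z^{C}_{y}\Bigr)+4\sum_{C\ \mathrm{heavy}}e(C).
\]
Averaging over the $s$ values of $\ell$ completes the proof.
\end{proof}

The randomness of the field enters only through the following observation, which allows a shift towards the origin without any tail estimate.

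\begin{lem}\label{lem:shift}
Let $Q\subset\mathcal V$ be finite and non-empty, let $\zeta_{Q}$ be the sign of $\sum_{x\in Q}h_{x}$, and let $0\le u\le\eps/\sqrt{\#Q}$. Then $\E f(\eta-u\zeta_{Q}\one_{Q})\le2\,\E f(\eta)$ for any Borel function $f\ge0$.
\end{lem}

\begin{proof}
The shift replaces the standard Gaussian variable $\hat h:=(\#Q)^{-1/2}\sum_{x\in Q}h_{x}$ by $\hat h-\alpha\zeta_{Q}$, where $\alpha:=u\sqrt{\#Q}/\eps\le1$. It does not affect the orthogonal component of $h$, which is independent of $\hat h$. The density of $\hat h-\alpha\zeta_{Q}$ relative to the standard Gaussian law is
\[
e^{-\alpha w-\alpha^{2}/2}\one_{\{w>-\alpha\}}+e^{\alpha w-\alpha^{2}/2}\one_{\{w<\alpha\}}.
\]
This is at most $1$ if $|w|\ge\alpha$, and at most $2\cosh(\alpha^{2})e^{-\alpha^{2}/2}\le2$ otherwise.
\end{proof}

Finally, we need partitions that cut few edges. We use the random partitions of \cite{CKR,FRT}, whose advantage is that their bounds telescope over scales. This replaces the doubling property. Give the vertices independent uniform labels in $(0,1)$. For $\rho\in\mathbb N$, let $\mathcal P_{\rho}$ be the partition in which $x$ and $y$ belong to the same cluster if and only if $B(x,\rho)$ and $B(y,\rho)$ have the same vertex of least label.

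\begin{lem}\label{lem:partition}
\begin{enumerate}
\item Each cluster of $\mathcal P_{\rho}$ is contained in a ball of radius $\rho$.
\item An edge $xy$ joins two different clusters with probability at most
\[
\log\bigl(\#B(x,\rho+1)/\#B(x,\rho-1)\bigr).
\]
\item For $t\in\{0,\ldots,\rho\}$, the expected number of clusters meeting $B(x,t)$ is at most
\[
\#B(x,\rho+t)/\#B(x,\rho-t).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) is clear. For (2), the vertices $x$ and $y$ are in the same cluster whenever the least label in $B(x,\rho+1)$ occurs in $B(x,\rho-1)$, and $1-w^{-1}\le\log w$. For (3), suppose that the cluster defined by a vertex $y$ meets $B(x,t)$. Then $y\in B(x,\rho+t)$, and the label of $y$ is at most every label in $B(x,\rho-t)$. For a given $y$, this has probability at most $1/\#B(x,\rho-t)$.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:tension}}]
Set $t:=(\Omega n^{2})^{-1/3}$. Fix $j\in\{0,\ldots,n-1\}$, and set $s:=3^{j}$ and $u:=tJ/s$. Let $\rho\in\{ns,\ldots,2ns-1\}$ and fix a realization of $\mathcal P_{\rho}$, chosen independently of $h$. Its clusters have diameter at most $4ns\le r$ and cardinality at most $4Nn^{2}s^{2}$.

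Let $S=[a,a+3s]\in\mathcal S_{j+1}$. Call $C\in\mathcal C$ light if $\#Q_{C}\le\eps^{2}/u^{2}$, and in that case set $\eta^{C}:=\eta-u\zeta_{Q_{C}}\one_{Q_{C}}$. By \eqref{eq:derivative} and Lemma \ref{lem:shift},
\[
\E\Delta_{C}=2\int_{0}^{u}\sum_{x\in Q_{C}}\E\delta_{x}(\eta-w\zeta_{Q_{C}}\one_{Q_{C}})\,dw\le4u\sum_{x\in Q_{C}}\E\delta_{x}.
\]
Next apply Lemma \ref{lem:exchange} to the fields $\eta\wedge\eta^{C}$ and $\eta\vee\eta^{C}$. As $z^{C}_{x}\le\delta_{x}(\eta)$ by \eqref{eq:z-delta}, we obtain
\[
\frac{4J}{s}\sum_{x\in Q_{C}^{\circ}}z^{C}_{x}\le\frac2t\bigl(\cL_{C}(\eta)+\cL_{C}(\eta^{C})+4e(Q_{C})\bigr),
\]
and $\E\cL_{C}(\eta^{C})\le2\,\E\cL_{C}(\eta)$ by Lemma \ref{lem:shift}. Inserting these bounds into Lemma \ref{lem:cut} gives
\begin{equation}\label{eq:one-slab}
\E T\le4u\sum_{a<g(x)<a+3s}\E\delta_{x}+\frac6t\sum_{C\in\mathcal C}\E\cL_{C}+\frac8t\sum_{C\in\mathcal C}\E e(Q_{C})+4\sum_{C\ \mathrm{heavy}}\E e(C).
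\end{equation}

We average \eqref{eq:one-slab} over the $r/(3s)$ intervals $S\in\mathcal S_{j+1}$. For a given cluster $C$, the sets $Q_{C}$ belonging to different intervals are disjoint. Hence $C$ is heavy for at most $\#C\cdot u^{2}/\eps^{2}\le4\Omega n^{2}t^{2}$ intervals. Using also Lemma \ref{lem:add}, we find
\begin{equation}\label{eq:one-scale}
\E T\le12t\theta+\frac{18}{t}(\kappa_{j}-\kappa_{j+1})+\Bigl(\frac{24}{t}+48\Omega n^{2}t^{2}\Bigr)\frac sr\,\E e(M).
\end{equation}

Only the factor $\E e(M)$ in \eqref{eq:one-scale} depends on the partition. By Lemma \ref{lem:partition}-(2), the average of $\frac sr\E e(M)$ over $\mathcal P_{\rho}$ and over the $ns$ values of $\rho$ is at most
\[
\frac{2J}{nr}\sum_{x\in M}\E\delta_{x}\cdot\log\frac{\#B(x,2n3^{j})}{\#B(x,n3^{j}-1)}.
\]
Since $2n3^{j}\le n3^{j+1}-1$, for each $x$ the sum of these logarithms over $j\in\{0,\ldots,n-1\}$ is at most $\log V(r)\le3\log r\le7n$. The sum over $j$ of the last display is therefore at most $14\theta$. Summing \eqref{eq:one-scale} over $j$ and using Lemma \ref{lem:budget}, we conclude that
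\[
n\,\E T\le12nt\theta+\frac{72}{t}\theta+14\Bigl(\frac{24}{t}+48\Omega n^{2}t^{2}\Bigr)\theta.
\]
Thus $\E T\le\bigl(12t+408(nt)^{-1}+672\,\Omega nt^{2}\bigr)\theta$. Our choice of $t$ gives $t\le(nt)^{-1}=\Omega nt^{2}=(\Omega/n)^{1/3}$, and the theorem follows.
\end{proof}

\section{Exponential decay of the boundary influence}\label{sec:decay}

In this section we prove Theorems \ref{thm:main} and \ref{thm:finite}. We first combine Theorem \ref{thm:tension} with the identity of \cite[Section 3.2]{AP}, whose short derivation is included in the proof below.

\begin{prop}\label{prop:contraction}
There exists a universal constant $c_{1}$ with the following property. Let $n\in\mathbb N$, $r=9^{n}$ and $N\in[1,r]$, and assume that $V(\rho)\le N\rho^{2}$ for any $\rho\in[1,12r]$. Then for any non-empty set $I$ contained in a ball of radius $12r$,
\[
\sum_{x\in I}m_{81r}(x)\le c_{1}\Bigl(\frac{\Omega^{5/2}}{n}\Bigr)^{1/3}\sum_{d(x,I)\le4r}m_{r}(x).
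\]
\end{prop}

\begin{proof}
We use the notation of Section \ref{sec:tension}. Let $\Lambda':=I\cup\Lambda$, and let $D'$ be the function $D$ for the domain $\Lambda'$. As $w\to\pm\infty$, the field $\eta+w\one_{I}$ freezes the spins in $I$ at $\pm1$. Hence $D'(\eta+w\one_{I})$ tends to $F^{+-}-F^{+}$ as $w\to\infty$ and to $F^{-}-F^{-+}$ as $w\to-\infty$. By \eqref{eq:derivative},
\[
2\int_{-\infty}^{\infty}\sum_{x\in I}\delta^{\Lambda'}_{x}(\eta+w\one_{I})\,dw=T(\eta).
\]
The right-hand side does not depend on $h|_{I}$. The average of $\eta$ over $I$ is independent of the orthogonal component of $h$, and its density is at most $\sqrt{\#I}/\eps$. Therefore
\[
\sum_{x\in I}\E\delta^{\Lambda'}_{x}\le\frac{\sqrt{\#I}}{\eps}\,\E T\le\frac{12r\sqrt N}{\eps}\,\E T.
\]
We have $\Lambda'\subset B(x,81r)$ for $x\in I$ and $B(x,r)\subset\Lambda$ for $x\in M$. The assertion now follows from the monotonicity of the influence in the domain, Theorem \ref{thm:tension} and $\sqrt N\,J/\eps\le\sqrt\Omega$.
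\end{proof}

Iterating this inequality gives a high power of decay at one scale.

\begin{prop}\label{prop:power}
There exists a universal constant $c_{2}\ge1$ with the following property. Set $k:=\lceil c_{2}\Omega^{5/2}\rceil$ and $R:=81^{2k}$. If $V(\rho)\le N\rho^{2}$ for any $\rho\in[1,R]$, then $m_{R}(o)\le R^{-4}$ for any $o\in\mathcal V$.
\end{prop}

\begin{proof}
Choose $c_{2}\ge1$ so that $c_{1}c_{2}^{-1/3}\le81^{-20}$, and set $r_{i}:=81^{2k-i}$ for $i\in\{0,\ldots,k\}$. Since $N\le k\le r_{k}$, Proposition \ref{prop:contraction} applies with $r=r_{i}$ for each $i\ge1$, with a factor at most $81^{-20}$.

Take independent partitions $\mathcal P^{(i)}$ distributed as $\mathcal P_{12r_{i}}$, for $i\in\{1,\ldots,k\}$. Apply Proposition \ref{prop:contraction} to the cluster of $o$ in $\mathcal P^{(1)}$, cover the resulting neighborhood by clusters of $\mathcal P^{(2)}$, apply the proposition to each of those, and so on. After $k$ steps we get $m_{R}(o)\le81^{-20k}Z=R^{-10}Z$. Here $Z$ is the number of sequences $(C_{1},\ldots,C_{k},x)$ with
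\[
C_{i}\in\mathcal P^{(i)},\qquad o\in C_{1},\qquad d(C_{i},C_{i+1})\le4r_{i}\ \ (i<k),\qquad d(C_{k},x)\le4r_{k}.
\]
The diameter of $C_{i}$ is at most $24r_{i}$. A downward induction therefore gives $d(x,C_{i})\le5r_{i}$ for any $i$, and then $d(o,x)\le29r_{1}\le R$. By independence, Lemma \ref{lem:partition}-(3) and $17r_{i+1}\le7r_{i}$, the expectation of $Z$ is at most
\[
\sum_{x\in B(o,R)}\ \prod_{i=1}^{k}\frac{\#B(x,17r_{i})}{\#B(x,7r_{i})}\le\sum_{x\in B(o,R)}\#B(x,17r_{1})\le V(R)^{2}\le R^{6}.\qedhere
\]
\end{proof}

The passage to exponential decay is standard. We use the disagreement representation of \cite[Section 3]{AHP}, written in terms of open edges.

\begin{lem}\label{lem:bootstrap}
Let $R,L\in\mathbb N$ and $\ell:=2R+2$. Then $m_{L}(o)\le\bigl(V(\ell)\sup_{x}m_{R}(x)\bigr)^{\lfloor L/\ell\rfloor}$ for any $o\in\mathcal V$.
\end{lem}

\begin{proof}
Fix $\eta$ and a finite set $\Lambda$, and let $\sigma,\sigma'$ be independent with laws $\mu^{+}_{\Lambda,\eta},\mu^{-}_{\Lambda,\eta}$. Mark each edge $xy\in\mathcal E_{\Lambda}$ independently with probability $1-e^{-4\beta J_{xy}}$. Call $xy$ \emph{open} if it is marked and $\sigma_{x}=\sigma_{y}=-\sigma'_{x}=-\sigma'_{y}$, and \emph{positive} if moreover $\sigma_{x}=1$.

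Consider the joint weight of $\sigma$, $\sigma'$ and the set of open edges. The field factors depend only on $\sigma+\sigma'$. So does the factor of an edge that is not open: if $\sigma\ne\sigma'$ at both endpoints, it equals $e^{-2\beta J_{xy}}$ whatever the signs are. Hence exchanging $\sigma$ and $\sigma'$ on an open component that avoids $\partial\Lambda$ preserves the weight. Since $\delta^{\Lambda}_{x}$ is the mean of $(\sigma_{x}-\sigma'_{x})/2$, it follows that
\begin{equation}\label{eq:disagreement}
\delta^{\Lambda}_{x}(\eta)=\mathrm{Prob}\bigl(\textrm{$x$ is joined to $\partial\Lambda$ by positive edges}\bigr).
\end{equation}

Take $\Lambda=B(o,L)$ and $K:=\lfloor L/\ell\rfloor$, which we may assume to be positive. Given a path of positive edges from $y_{0}:=o$ to $\partial\Lambda$, let $y_{i+1}$ be the vertex that follows its last visit to $B(y_{i},\ell-1)$. Then $y_{0},\ldots,y_{K-1}$ are at mutual distances at least $\ell$, consecutive ones are at distance exactly $\ell$, and each $y_{i}$ is joined to $\partial B(y_{i},R)$ by positive edges meeting $B(y_{i},R)$.

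There are at most $V(\ell)^{K}$ such sequences. Fix one. Its balls $B(y_{i},R)$ lie in $\Lambda$ and are pairwise disjoint and non-adjacent, so the $K$ connection events are independent given the spins outside these balls. Each event is increasing in $\sigma$ and decreasing in $\sigma'$. By the FKG inequality and \eqref{eq:disagreement}, its conditional probability is at most $\delta^{B(y_{i},R)}_{y_{i}}(\eta)$. These $K$ bounds depend on disjoint sets of variables $h_{x}$, so a union bound and the expectation $\E$ complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:finite}}]
Let $R$ be as in Proposition \ref{prop:power}, and choose the universal constant $c_{0}$ so large that $4R\le\xi$. With $\ell=2R+2\le4R$, we have $V(\ell)\sup_{x}m_{R}(x)\le16NR^{-2}\le16/R\le e^{-1}$. Lemma \ref{lem:bootstrap} gives $m_{L}(x)\le e^{-\lfloor L/\ell\rfloor}\le e^{1-L/\xi}$.
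\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:main}}]
The hypothesis implies that $\sup_{1\le r\le\xi}V(r)/r^{2}=o((\log\xi)^{2/5})$ as $\xi\to\infty$. For sufficiently large $\xi$, the number $N:=(c_{0}^{-1}\log\xi)^{2/5}(1+J/\eps)^{-2}$ therefore satisfies the assumptions of Theorem \ref{thm:finite}, with this same value of $\xi$.
\end{proof}

\section{Long-range order at volume growth $r^{2}(\log r)^{\gamma}$}\label{sec:example}

In this last section we prove Theorem \ref{thm:example}. The graph is obtained by joining copies of $\Z^{2}$ along sparse grids, in the manner of Laakso \cite{Laa}. The ratios of consecutive mesh sizes tend to infinity; such unbounded scale ratios are also used to reach a borderline geometry in \cite{Kaj}, where the device is attributed to Barlow. Long-range order is then proved by the Peierls argument of \cite{DZ} and a coarse graining modelled on \cite{FFS}. We fix $\gamma>0$, and $c$ denotes positive constants that depend only on $\gamma$ and may change from line to line.

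\begin{dfn}
Set $a_{k}:=k+\lfloor2^{k/\gamma}\rfloor$ for $k\in\mathbb N$. A \emph{$k$-line} is a row or column of $\Z^{2}$ whose constant coordinate is congruent to $2^{a_{k}}$ modulo $2^{a_{k}+1}$. Let $\bW:=\bigoplus_{k\in\mathbb N}\Z/2\Z$, with standard basis $(\mathbf e_{k})$. The graph $G_{\gamma}$ has vertex set $\Z^{2}\times\bW$ and two kinds of edges:
\begin{enumerate}
\item $(z,w)$ is joined to $(z',w)$ if $z$ and $z'$ are neighbors in $\Z^{2}$;
\item $(z,w)$ is joined to $(z,w+\mathbf e_{k})$ if $z$ lies on a $k$-line.
\end{enumerate}
We set $o:=(0,0)$. For $j\ge0$, let $\bW_{j}$ be the span of $\{\mathbf e_{k}\mid a_{k}<j\}$ and set $N_{j}:=\#\bW_{j}$. A \emph{$j$-block} is the product of a square $\{0,\ldots,2^{j}-1\}^{2}+2^{j}z$, $z\in\Z^{2}$, and a coset of $\bW_{j}$. Two $j$-blocks are \emph{adjacent} if an edge joins them.
\end{dfn}

The graph $G_{\gamma}$ is connected and has degree at most $6$. We have $N_{0}=1$, $N_{j+1}\le2N_{j}$ and $c^{-1}(1+j)^{\gamma}\le N_{j}\le c(1+j)^{\gamma}$. A square with at most $2^{j}$ rows and columns meets $k$-lines for at most two indices $k$ with $a_{k}\ge j$. Hence each $j$-block is adjacent to at most six others, and
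\begin{equation}\label{eq:growth}
V(r)\le4(2r+1)^{2}N_{j}\qquad\textrm{whenever $2r<2^{j}$.}
\end{equation}
In particular $V(r)=O(r^{2}(\log r)^{\gamma})$. A $j$-block has $4^{j}N_{j}$ vertices and diameter at most $c2^{j}$, as the paths in the next proof show, so this is the exact order of growth.

In this section $\partial_{\mathrm e}A$ denotes the set of edges with exactly one endpoint in $A$.

\begin{lem}\label{lem:isoperimetry}
Let $B$ be a $j$-block or the union of two adjacent $j$-blocks, and let $A\subset\Z^{2}\times\bW$. Then $\#(B\cap A)\wedge\#(B\setminus A)$ is at most $c2^{j}$ times the number of edges of $\partial_{\mathrm e}A$ contained in $B$.
\end{lem}

\begin{proof}
The set $B$ is the product of a rectangle with sides $2^{j}$ or $2^{j+1}$ and a coset of a subgroup $\bW'$. This subgroup is spanned by vectors $\mathbf e_{k}$, for each of which some $k$-line crosses the rectangle. Fix one such line for each of these $k$.

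Let $(z,w)$ and $(z',w')$ be independent uniform points of $B$, and join them as follows. Move to one end of the row of $z$ and traverse that row, changing $w_{k}$ to $w'_{k}$ at each of the chosen lines that is a column. Return to the column of $z'$, traverse it in the same way to correct the remaining coordinates, and return to $z'$.

Each row or column involved is passed at most three times. At a given place in a given pass, the $\bW$-coordinate is uniform on the coset and independent of $(z,z')$. Hence any given edge is used with probability at most $c/(2^{j}\#\bW')\le c2^{j}/\#B$. On the other hand, the path uses an edge of $\partial_{\mathrm e}A$ with probability at least $\#(B\cap A)\,\#(B\setminus A)/(\#B)^{2}$. Comparing the two bounds proves the lemma.
\end{proof}

Let $\mathfrak A_{n}$ be the family of finite connected sets $A\ni o$ with connected complement and $\#\partial_{\mathrm e}A=n$.

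\begin{lem}\label{lem:contour}
For each $A\in\mathfrak A_{n}$ there is a walk from $o$ of length at most $cn$ that visits all endpoints of the edges in $\partial_{\mathrm e}A$. In particular, $\#\mathfrak A_{n}\le e^{cn}$.
\end{lem}

\begin{proof}
We first check that the cycle space of $G_{\gamma}$ over $\Z/2\Z$ is generated by $4$-cycles. Modulo the unit squares, each plane $\Z^{2}\times\{w\}$ may be contracted to a point. The union of the $k$-lines is connected, so all edges between the planes $w$ and $w+\mathbf e_{k}$ are then equivalent modulo $4$-cycles. What remains is the hypercube on $\bW$. Its cycle space is generated by its squares, and each of these is realized at a crossing of a $k$-line and a $k'$-line.

We now use \cite[Lemma 1]{Tim}: if a family of cycles generates the cycle space, and a minimal edge cutset between two vertices is split into two non-empty parts, then some cycle of the family meets both parts. Thus $\partial_{\mathrm e}A$ is connected when two edges lying on a common $4$-cycle are regarded as neighbors. Moreover, some edge of $\partial_{\mathrm e}A$ is within distance $n$ of $o$, since otherwise $n+1$ columns of the plane of $o$ would each contain such an edge. Traversing a spanning tree of $\partial_{\mathrm e}A$ gives the walk. The counting bound follows because $\partial_{\mathrm e}A$ determines $A$.
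\end{proof}

For a finite set $A$, let $A_{j}$ be the union of the $j$-blocks that have more than half of their vertices in $A$, so that $A_{0}=A$. Set $E_{n,j}:=n2^{-j}N_{j}^{-1}\log(2N_{j})$.

\begin{lem}\label{lem:coarse}
For each $n\in\mathbb N$ there exists $j_{n}\ge0$ with $2^{j_{n}}N_{j_{n}}\le cn$ such that the following hold:
\begin{enumerate}
\item $\#(A_{j}\triangle A_{j+1})\le c2^{j}n$ for any $A\in\mathfrak A_{n}$ and any $j\ge0$.
\item $A_{j}=\emptyset$ for any $A\in\mathfrak A_{n}$ and any $j>j_{n}$.
\item $\#\{A_{j}\mid A\in\mathfrak A_{n}\}\le\exp(cE_{n,j})$ for any $j\le j_{n}$.
\end{enumerate}
\end{lem}

\begin{proof}
Summing Lemma \ref{lem:isoperimetry} over the $j$-blocks gives $\#(A\triangle A_{j})\le c2^{j}n$, and hence (1).

Call two adjacent $j$-blocks a \emph{boundary pair} if exactly one of them lies in $A_{j}$. By Lemma \ref{lem:isoperimetry}, the union of a boundary pair contains at least $c^{-1}2^{j}N_{j}$ edges of $\partial_{\mathrm e}A$. Each edge lies in at most six such unions, so there are at most $M_{j}:=cn2^{-j}N_{j}^{-1}$ boundary pairs, where we take $c\ge1$. Let $j_{n}$ be the largest $j$ with $M_{j}\ge1$. The boundary pairs determine the finite set $A_{j}$, and (2) follows.

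For (3), list the boundary pairs in the order in which the walk of Lemma \ref{lem:contour} first enters them. Let $k_{i}$ be the integer part of $2^{-j}$ times the number of steps between the $(i-1)$-th and the $i$-th entrance, counting from $o$ when $i=1$. Then $\sum_{i}k_{i}\le cM_{j}N_{j}$. Given $k_{i}$ and the preceding pair, the $i$-th pair lies in a known ball of radius $c(1+k_{i})2^{j}$. By \eqref{eq:growth} and $N_{j+1}\le2N_{j}$, this leaves at most $c(1+k_{i})^{3}$ choices for it. Bounding the indicator of the constraint on $\sum_{i}k_{i}$ by $\exp(cM_{j}-\sum_{i}k_{i}/N_{j})$, we see that the number of lists is at most
\[
e^{cM_{j}}\sum_{0\le m\le M_{j}}\Bigl(\sum_{k\ge0}c(1+k)^{3}e^{-k/N_{j}}\Bigr)^{m}\le\exp\bigl(cM_{j}\log(2N_{j})\bigr).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:example}}]
Let $\gamma>2$ and $G=G_{\gamma}$. The complement of a finite set has exactly one infinite component, because this is true in each plane and neighboring planes are joined by infinitely many edges. Hence $B(o,L)$ is contained in a finite set $\Lambda$ with connected complement. By monotonicity and spin-flip symmetry, it suffices to show that $\E\mu^{+}_{\Lambda,\eps h}(\sigma_{o}=-1)\le\frac14$ for any such $\Lambda$.

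Let $h^{A}$ be $h$ with its signs reversed on $A$, and set $\Gamma_{A}:=F^{+}(\eps h)-F^{+}(\eps h^{A})$. Given $h$ off $A$, the variable $\Gamma_{A}$ is an odd function of $h|_{A}$ whose partial derivatives are bounded by $2\eps$. Also, $\Gamma_{A}-\Gamma_{A'}$ has the same law as $\Gamma_{A\triangle A'}$. As in \cite[Lemma 3.1]{DZ}, Gaussian concentration therefore gives
\begin{equation}\label{eq:subgaussian}
\mathbb P(|\Gamma_{A}-\Gamma_{A'}|>\lambda)\le2\exp\Bigl(-\frac{\lambda^{2}}{8\eps^{2}\#(A\triangle A')}\Bigr).
\end{equation}

For $n\in\mathbb N$ and $j\le j_{n}$, Lemma \ref{lem:coarse} shows that there are at most $\exp(cE_{n,j})$ pairs $(A_{j},A_{j+1})$ with $A\in\mathfrak A_{n}$. By \eqref{eq:subgaussian} and a union bound, we can choose $c$ so that, on an event $\mathcal G$ of probability at least $\frac78$,
\[
|\Gamma_{A_{j}}-\Gamma_{A_{j+1}}|\le c\eps\bigl(2^{j}n(E_{n,j}+\log(2n))\bigr)^{1/2}
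\quad\textrm{for any $n\in\mathbb N$, $j\le j_{n}$ and $A\in\mathfrak A_{n}$.}
\]
Since $\gamma>2$, we have $\sum_{j}(N_{j}^{-1}\log(2N_{j}))^{1/2}<\infty$. Moreover, $2^{j_{n}}N_{j_{n}}\le cn$ implies $2^{j_{n}}\le cn/\log(2n)$. Summing over $j$ and using $\Gamma_{\emptyset}=0$, we obtain $|\Gamma_{A}|\le c\eps n$ on $\mathcal G$. Thus, for all sufficiently small $\eps$, we have $|\Gamma_{A}|\le n$ on $\mathcal G$ for any $n$ and any $A\in\mathfrak A_{n}$.

Suppose now that $\sigma_{o}=-1$, and let $A$ be the minus component of $o$ together with the finite components of its complement. Then $A\subset\Lambda$, $A\in\mathfrak A_{n}$ for some $n$, and the spins disagree across each edge of $\partial_{\mathrm e}A$. Reversing both $\sigma$ and $h$ on $A$ preserves the Gaussian density and lowers the energy by $2n$. It therefore multiplies the joint density of $(h,\sigma)$ by $e^{2\beta n-\beta\Gamma_{A}}$, which is at least $e^{\beta n}$ on $\mathcal G$. For each fixed $A$ this map is injective and preserves the product of Lebesgue and counting measure. Hence, by Lemma \ref{lem:contour},
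\[
\E\mu^{+}_{\Lambda,\eps h}(\sigma_{o}=-1)\le\frac18+\sum_{n\ge1}e^{cn-\beta n}\le\frac14
\]
for all sufficiently large $\beta$.
\end{proof}

\end{document}
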